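\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\BB}{\mathbf B}
\newcommand{\EE}{\mathbf E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}}
\newcommand{\Ext}{\mathrm{Ext}}
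\newcommand{\map}{\mathrm{map}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title{Higher operations in differential cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, on the site of smooth manifolds, the sheaf of $p$-forms has no higher cohomology and no higher Ext groups with coefficients in the sheaf of $q$-forms. This extends the theorems of Palais, Freed--Hopkins and Navarro--Sancho on natural differential forms from cohomological degree zero to all degrees. It follows that the differential cohomology theories built from spectra and forms, with all their higher and multilinear stable operations, are equivalent to spectra with a filtration on their real chains. We compute the resulting bigraded differential Steenrod algebra, the unstable operations on smooth Deligne cohomology in all degrees and weights, and the groups $H^i(\BB_\nabla G;\Omega^q)$ for every Lie group $G$.
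\end{abstract}

\tableofcontents

\section{Introduction}

The cohomology of Eilenberg--MacLane spaces plays two roles in topology. It lists the primary cohomology operations. It also supplies the $k$-invariants with which Postnikov towers, and hence operations of higher order, begin. In differential cohomology these roles are played by different groups.

\medskip
Let $\Z(p)=[\Z\to\Omega^0\to\cdots\to\Omega^{p-1}]$ be the smooth Deligne complex of weight $p$, with $\Z$ in degree zero, and let $K(p,n)$ be the smooth stack representing $H^n(-;\Z(p))$. Then $K(n,n)=\BB^{n-1}U(1)_\nabla$ classifies higher circle bundles with connection, and primary differential operations are morphisms $K(n,n)\to K(m,m)$. However, the delooping of $K(m,m)$ is $K(m,m+1)$ rather than $K(m+1,m+1)$. To build one theory out of others, or to do obstruction theory, one therefore needs all of the groups
\begin{equation}\label{eq goal}
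H^m\big(K(p,n);\Z(q)\big)=\pi_0\mathrm{Map}\big(K(p,n),K(q,m)\big)\;,
\end{equation}
and their stable analogues for generalized theories. Our goal is to compute them. We first review what is known for the various sources and targets involved.

\paragraph{Operations from $\Omega^p$ to $\Omega^q$.}
Palais \cite{Pa} characterized the exterior derivative among natural linear operations on forms; see also \cite{KMS}. Freed and Hopkins \cite{FH}, for $p=1$, and Navarro and Sancho \cite{NS}, for all $p\geq1$, proved that every morphism of sheaves of sets $\Omega^p\to\Omega^q$ is a polynomial in $\omega$ and $d\omega$. This computes $H^0(\Omega^p;\Omega^q)$.

\paragraph{Operations from $K(n,n)$ to $K(m,m)$.}
Grady and Sati \cite{GS} used \cite{NS} to characterize the groups \eqref{eq goal} for $p=n$ and $q=m$, and they refined the odd Steenrod squares. Degree zero information suffices there, because $H^m(X;\Z(m))$ is assembled from the closed forms on a stack $X$ and the homotopy type of $X$. They also observed that their refined squares contain no identity, and argued that one should not expect a differential Steenrod algebra.

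\paragraph{Operations from bundles and connections to $\Omega^q[i]$.}
For the stack $\BB G$ of principal bundles, Bott \cite{Bo} computed $H^i(\BB G;\Omega^q)$ in all degrees. For the stack $\BB_\nabla G$ of bundles with connection, the main theorem of \cite{FH} is the case $i=0$. Grady \cite{Gr} studied the differential cohomology and differential $K$-theory of $\BB_\nabla G$. He also singled out the sheaves $X$ with $H^i(X;\Omega^q)=0$ for all $i>0$, and proved the de Rham theorem for simplicial objects in this class. To apply this to connections, one has to know whether $\Omega^1$ belongs to the class.

\paragraph{Operations from $\Omega^p$ to $\Omega^q[i]$.}
These are the missing groups, and we know of no earlier computation of them for $p,i>0$. A cochain assigns a $q$-form on $U_0$ to every string of smooth maps $U_0\to\cdots\to U_i$ and every $p$-form on $U_i$. It need not depend continuously on these data, so the reduction to invariant theory used for $i=0$ is not available. Discontinuous classes do occur nearby: for closed forms, $\Ext^p(\Omega^p_{\rm cl},\Omega^0)$ is the space of all additive maps $\R\to\R$ modulo the continuous ones (Remark \ref{Rem closed}).

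\medskip
Our results are the following.
\begin{itemize}
\item For $i>0$, the groups $H^i(\Omega^p;\Omega^q)$ and $\Ext^i(\Omega^p,\Omega^q)$ vanish (Theorem \ref{Thm main}).
\item The stable $\infty$-category generated by constant sheaves of spectra and the sheaves $\Omega^p$ is equivalent to that of spectra $E$ with a filtration on $E\otimes\R$ (Theorem \ref{Thm filtered}). It contains all Hopkins--Singer theories. The equivalence respects multilinear maps, and no finiteness hypothesis is needed.
\item A differential Steenrod algebra exists once degree and weight are allowed to vary independently. We compute it in Corollary \ref{Cor Steenrod}, and the groups \eqref{eq goal} in Theorem \ref{Thm unstable}.
\item For every Lie group, $H^i(\BB_\nabla G;\Omega^{2k})$ is the smooth group cohomology $H^i_{\rm sm}(G;\Sym^k\fg^*)$, and the groups with coefficients in odd forms vanish (Theorem \ref{Thm CW}).
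\end{itemize}

The proof of the first statement compares smooth forms with the Hochschild complex of $C^\infty(U)$, regarded as an abstract $\Q$-algebra. Operations out of this complex are easy to compute, but its homology is far larger than $\Omega^*(U)$. We show that the difference disappears after adjoining rapidly convergent infinite sums. We then realize such sums inside manifolds, which forces every operation of every degree to respect them.

Several ideas come from elsewhere. The use of multiplication by $2$, and of the operator $1-\mathrm{shift}$ to encode infinite sums, is borrowed from the condensed mathematics of Clausen and Scholze \cite{Sc,CS}. Hochschild complexes of sequence algebras relative to finitely valued sequences, and flatness over $\ell^\infty$, were used by Corti\~nas \cite{Cor}. Our localization step is in the spirit of Wodzicki's excision theorem for flat functions \cite{Wo}. We prove what we need of these. The description by filtrations is a smooth counterpart of Beilinson's absolute Hodge cohomology \cite{Be}; compare \cite{HQ}.

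\medskip
Sec.~\ref{Sec Form} is devoted to the acyclicity theorem. We state it in Sec.~\ref{Sec Stack}, treat operations on functions in Sec.~\ref{Sec Scale}, compare algebraic and smooth forms in Sec.~\ref{Sec Seq}, and finish the proof in Sec.~\ref{Sec Gen}. Sec.~\ref{Sec Steenrod} draws the consequences: filtered spectra in Sec.~\ref{Sec Fil}, stable and unstable operations in Sec.~\ref{Sec Ops}, and moduli stacks of connections in Sec.~\ref{Sec App}.

\section{Formulation of higher operations in differential cohomology}
\label{Sec Form}

\subsection{Stacks and sheaves of differential forms}
\label{Sec Stack}

We work on the site of second countable smooth manifolds with all smooth maps. Its $\infty$-category of stacks agrees with the one defined on cartesian spaces; see \cite{ADH,BNV} for background. The homotopy type of a stack $X$ is denoted $\Pi X$. Constant sheaves of spectra $\underline E$ are homotopy invariant, and their cohomology on $X$ is $E^*(\Pi X)$.

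We write $\cO=\Omega^0$. For a real vector space $V$, let $\Omega^q_V$ be the sheaf of $q$-forms that locally take values in a finite-dimensional subspace of $V$. It has no higher cohomology on manifolds, and it is rational. Hence $R\Hom(\cF,\Omega^q_V)$, for a complex of presheaves $\cF$, may be computed in presheaves or in sheaves, and over the sphere spectrum, over $\Z$ or, after rationalizing $\cF$, over $\Q$. Throughout Sec.~\ref{Sec Form} we compute in presheaves of $\Q$-vector spaces, and tensor products of presheaves are over $\Q$. The internal Hom is
$$
R\iHom(\cF,\Omega^q_V)(Y)=R\Hom\big(\cF,\Omega^q_V(Y\times-)\big)\;,
$$
and $H^i(X;\Omega^q_V)=\Ext^i(\Q[X],\Omega^q_V)$.

\begin{definition}
The \emph{Hodge cohomology} of a stack $X$ is the bigraded algebra $\cH(X)=\bigoplus_{i,q}H^i(X;\Omega^q)$. We call $X$ \emph{acyclic} if $H^i(X;\Omega^q)=0$ for all $i>0$ and all $q$.
\end{definition}

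The symbol $\R[x,y,\dots]$ will denote a free graded-commutative algebra, with signs determined by total degree.

\begin{theorem}[Acyclicity theorem]\label{Thm main}
\leavevmode
\begin{enumerate}
\item[{\rm (a)}] For all $p,q\geq0$ and every real vector space $V$, the map
$$
\Omega^{q-p}_V\oplus\Omega_V^{q-p-1}\longrightarrow R\iHom(\Omega^p,\Omega^q_V)\;,\qquad
(\alpha,\beta)\longmapsto\big(\omega\mapsto\omega\wedge\alpha+d\omega\wedge\beta\big)
$$
is an equivalence. In particular, $\Ext^i(\Omega^p,\Omega^q)=0$ for $i>0$.
\item[{\rm (b)}] Let $p\geq1$, and let $\omega$ be the tautological form on the sheaf of sets $\Omega^p$. For every stack $X$,
$$
\cH(\Omega^p\times X)\cong\R[\omega,d\omega]\otimes_\R\cH(X)\;.
$$
In particular, the product of a manifold with finitely many sheaves of forms is acyclic.
\end{enumerate}
\end{theorem}

The proof occupies the next three subsections.

\subsection{Operations on functions via scaling}
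\label{Sec Scale}

A compactly supported distribution $u$ on a manifold $N$ defines a map of presheaves
$$
\Omega^q_V(N\times-)\to\Omega^q_V\;,\qquad \alpha\mapsto\langle u,\,t\mapsto\alpha|_{\{t\}\times-}\rangle\;.
$$
For any presheaf of sets $X$ it induces a slant product $H^i(N\times X;\Omega^q_V)\to H^i(X;\Omega^q_V)$, written $c\mapsto c/u$. This is natural in $X$. The following identities already hold for the maps of coefficients:
$$
c/\delta_t=c|_{\{t\}\times X}\;,\qquad (f\times 1)^*c/u=c/f_*u\;,\qquad (c/u)/u'=c/(u\otimes u')\;.
$$
Let $M$ be a presheaf of $\cO$-modules, with scalar multiplication $\mu:\R\times M\to M$. The rule $u\cdot c=\mu^*c/u$ makes $H^i(M\times X;\Omega^q_V)$ a module over the compactly supported distributions on $\R$, under multiplicative convolution. The element $\delta_2$ acts by the operator $[2]$ induced by doubling on $M$. Put $\pi_0(\varphi)=\varphi(0)$ and $\pi_1(\varphi)=\varphi'(0)$.

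\begin{lemma}\label{Lem linear}
The map $\Q[M]\to M$ identifies $\Ext^i(M\otimes\Q[X],\Omega^q_V)$ with the image of $\pi_1$ on $H^i(M\times X;\Omega^q_V)$. This image is the kernel of $[2]-2$.
\end{lemma}

\begin{proof}
The distributions $\pi_0$, $\pi_1$ and $\pi'=\delta_1-\pi_0-\pi_1$ are orthogonal idempotents, with $\delta_2\pi_0=\pi_0$ and $\delta_2\pi_1=2\pi_1$. We have $(\delta_t\pi')(\varphi)=\varphi(t)-\varphi(0)-t\varphi'(0)=O(t^2)$. So the series
$$
\sum_{k\geq0}2^k\,\delta_{2^{-k-1}}\,\pi'
$$
converges to a compactly supported distribution, and its product with $\delta_2-2$ telescopes to $\pi'$. Thus $[2]-2$ vanishes on the image of $\pi_1$ and is bijective on the kernel of $\pi_1$.

Consider vector spaces with an operator $[2]$ that split into a summand on which $[2]-2$ is nilpotent and a summand on which it is bijective. They are closed under kernels, cokernels and extensions. The first summand, which we call the linear part, is an exact functor on them. We apply this functor to two first quadrant spectral sequences converging to $H^*(BM\times X;\Omega^q_V)$, where $BM$ is the nerve of the additive group of $M$.

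The homology presheaves of $\Q[BM]$ are $\Lambda^b_\Q M$. The first spectral sequence has terms $\Ext^a(\Lambda^b_\Q M\otimes\Q[X],\Omega^q_V)$, on which $[2]$ acts by $2^b$. So the linear part of $H^{i+1}(BM\times X;\Omega^q_V)$ is $\Ext^i(M\otimes\Q[X],\Omega^q_V)$.

The second comes from the skeleta of $BM$. Its terms are the normalized subspaces of $H^i(M^j\times X;\Omega^q_V)$, consisting of the classes that vanish when any one of the $j$ variables is set to zero. By the chain rule, the operator $\pi_1$ of the module $M^j$ is $\sum_a\pi_1^{(a)}\prod_{b\neq a}\pi_0^{(b)}$, where the superscript indicates the variable. On normalized classes it vanishes unless $j=1$. So the same linear part is also $\pi_1H^i(M\times X;\Omega^q_V)$. The two identifications are induced by the maps of reduced chains $\widetilde\Q[M][1]\to\widetilde\Q[BM]\to M[1]$, which proves the lemma.
\end{proof}

\begin{corollary}\label{Cor functions}
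Theorem \ref{Thm main}{\rm(a)} holds for $p=0$. If $\overline\cO=\cO/\Q$, then $R\iHom(\overline\cO,\Omega^q_V)\simeq\Omega^{q-1}_V$. The complex $R\iHom(\cO\otimes\overline\cO^{\otimes k},\Omega^q_V)$ is concentrated in degree zero, and its sections are uniquely of the form
\begin{equation}\label{eq multi}
f_0\otimes\cdots\otimes f_k\longmapsto f_0\,df_1\cdots df_k\wedge\alpha+df_0\,df_1\cdots df_k\wedge\beta\;.
\end{equation}
\end{corollary}

\begin{proof}
The sheaf $\cO$ is represented by $\R$, with coordinate $x$. For a manifold $Y$, the groups $H^i(\R\times Y;\Omega^q_V)$ vanish for $i>0$. In degree zero the image of $\pi_1$ consists of the forms $x\alpha+dx\wedge\beta$ with $\alpha$ and $\beta$ on $Y$. Lemma \ref{Lem linear} gives the first claim. Restriction to $\Q\subset\cO$ sends $(\alpha,\beta)$ to $\alpha$, which gives the second. The third follows by the tensor-Hom adjunction.
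\end{proof}

\subsection{Algebraic and smooth forms via sequences}
\label{Sec Seq}

For a commutative $\Q$-algebra $A$ and an $A$-module $J$, let $CH(A;J)$ be the Hochschild complex over $\Q$, with $J\otimes_\Q A^{\otimes_\Q k}$ in homological degree $k$. Let $\cD=\bigoplus_k\Omega^k[k]$, with zero differential. There is a map of complexes of $\cO$-modules
$$
\varepsilon:CH(\cO;\cO)\longrightarrow\cD\;,\qquad f_0\otimes\cdots\otimes f_k\longmapsto f_0\,df_1\cdots df_k\;.
$$
We use the following theorem, due to Connes \cite{Co} for compact manifolds; see Teleman \cite{Te} and Pflaum \cite{Pf} for the general case. For every manifold $U$, the continuous extension of $\varepsilon$ to the completed Hochschild complex is a quasi-isomorphism
\begin{equation}\label{eq HKR}
C^\infty(U^{\bullet+1})\overset{\simeq}{\longrightarrow}\cD(U)\;.
\end{equation}
We will recover the completed complex from the uncompleted one by adjoining infinite sums.

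\begin{definition}
A \emph{tower} $M$ is a sequence of $\Q[\Z^n]$-modules, or complexes of them, $M_n$ for $n\geq0$, with $\Z^n$-equivariant transition maps $M_n\to M_{n+1}$. Here $\Z^n=\Z^n\times0\subset\Z^{n+1}$. We put
$$
\Phi M=\operatorname{colim}_n C_*(\Z^n;M_n)\;,
$$
where $C_*$ is the bar complex computing group homology. A tower is \emph{null} if $\Phi M$ has no homology. A map of towers is a \emph{$\Phi$-equivalence} if its cone is null.
\end{definition}

The functor $\Phi$ is exact and preserves quasi-isomorphisms, and there is a natural map $M_0\to\Phi M$. A nonnegatively graded chain complex of null towers is null. We write $\tau$ for the last generator of $\Z^{n+1}$.

\begin{lemma}\label{Lem swindle}
Suppose that each transition map of $M$ equals $(1-\tau)h$ for some $\Z^n$-equivariant map $h:M_n\to M_{n+1}$. Then $M$ is null.
\end{lemma}

\begin{proof}
The element $\tau$ acts trivially on $H_*(\Z^{n+1};M_{n+1})$, so the transition maps vanish on homology.
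\end{proof}

For a Fr\'echet space $F$, let $b_n(F)$ be the space of bounded functions $\Z^n\to F$ and $s_n(F)$ the space of rapidly decreasing ones. The group $\Z^n$ acts by translation, so that $(\tau y)(m,j)=y(m,j-1)$ for $(m,j)\in\Z^n\times\Z$. The tower $b(F)$ has as transition map the pullback $\pr^*$ along the projection $\Z^{n+1}\to\Z^n$. The tower $s(F)$ has as transition map the extension by zero, which we denote by $\kappa$. The sequence
$$
0\longrightarrow s_1(F)\overset{1-\tau}{\longrightarrow}s_1(F)\overset{\Sigma}{\longrightarrow}F\longrightarrow0
$$
is exact, as one sees by taking partial sums. Since $s_{n+1}(F)=s_1(s_n(F))$, summation gives a natural quasi-isomorphism
\begin{equation}\label{eq sum}
\Phi s(F)\overset{\simeq}{\longrightarrow}F\;.
\end{equation}

Let $L_n=b_n(\R)$, and let $P_n\subset L_n$ be the ring of $\Q$-valued functions taking finitely many values. It is a filtered union of finite products of copies of $\Q$, so every $P_n$-module is flat. Tensor products of towers over $P$ or $L$ are formed level by level, with the diagonal action.

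Fix manifolds $Y$ and $U$, and put $F=C^\infty(Y)$, $A=C^\infty(U)$ and $F'=C^\infty(Y\times U)$.

\begin{lemma}\label{Lem pure}
The $L_n$-module $b_n(A)$ is flat, and the multiplication map
$$
s_n(F)\otimes_{L_n}b_n(A)\longrightarrow s_n(F')
$$
is injective. Its image contains every $y\in s_n(F')$ whose values are all pure tensors.
\end{lemma}

\begin{proof}
Let $W$ be a real vector space and $M$ an $L_n$-module of functions $\Z^n\to W$. We claim that $z=\sum_{i=1}^rf_i\otimes x_i\in M\otimes_{L_n}b_n(A)$ is zero if $\sum_if_i(m)\otimes x_i(m)=0$ in $W\otimes_\R A$ for every $m$. Partition $\Z^n$ into sets $Z_0,\dots,Z_r$ as follows. On $Z_0$ the $x_i(m)$ are linearly independent. On $Z_j$, for $j\geq1$, there is a relation $x_j(m)=\sum_{i\neq j}a_i(m)x_i(m)$ with $|a_i(m)|\leq1$. This is possible because a linear relation can be divided by its largest coefficient. All $f_i$ vanish on $Z_0$, so $1_{Z_0}z=0$. For $j\geq1$, the element
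$$
1_{Z_j}z=\sum_{i\neq j}1_{Z_j}(f_i+a_if_j)\otimes x_i
$$
has $r-1$ terms, and the claim follows by induction. Taking for $M$ an ideal of $L_n$ gives flatness, and taking $M=s_n(F)$ gives injectivity.

Now let $y(m)=f(m)\otimes x(m)$, with both factors zero where $y(m)=0$. Choose increasing sequences of seminorms $p_a$ and $q_b$ defining $F$ and $A$. The numbers
$$
C_{ab}=\sup_m\,(1+|m|)^a\,p_a(f(m))\,q_b(x(m))
$$
are finite. Put $c_a=2^{-a}/(1+\max_{b\leq a}C_{ab})$ and $\lambda(m)=\sum_ac_a(1+|m|)^ap_a(f(m))$. Then $\lambda(m)q_b(x(m))\leq\sum_ac_aC_{ab}<\infty$ for every $b$. So $\lambda$ is finite and $\lambda x$ is bounded. Also $(1+|m|)^ap_a(f(m)/\lambda(m))\leq1/c_a$, with the convention $0/0=0$, so $f/\lambda$ is rapidly decreasing. Thus $y$ is the image of $(f/\lambda)\otimes\lambda x$.
\end{proof}

\begin{proposition}\label{Prop tensor}
Let $N$ be a tensor power of $b(A)$ over $P$. Then multiplication is a $\Phi$-equivalence
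$$
s(F)\otimes_Pb(A)\otimes_PN\longrightarrow s(F')\otimes_PN\;.
$$
\end{proposition}

\begin{proof}
We factor the map through $(s(F)\otimes_Lb(A))\otimes_PN$ and treat the two parts in turn.

\medskip
\noindent (i) \emph{From $P$ to $L$.} Consider the normalized bar complex, with terms
$$
s(F)\otimes_P(L/P)^{\otimes_Pr}\otimes_Pb(A)\otimes_PN\;,\qquad r\geq0\;.
$$
All $P_n$-modules are flat and $b_n(A)$ is flat over $L_n$, so this complex resolves $(s(F)\otimes_Lb(A))\otimes_PN$. It suffices to show that the terms with $r\geq1$ are null. Each has the form $s(F)\otimes_P(L/P)\otimes_PN'$, where the transition map $\pr^*$ of $N'$ satisfies $\tau\,\pr^*=\pr^*$.

Bounded integer-valued functions take finitely many values. Therefore
$$
L_n/P_n=\{\text{all functions }\Z^n\to\R/\Z\}\otimes_\Z\Q\;.
$$
Define $g:s_n(F)\to s_{n+1}(F)$ and $v:L_n/P_n\to L_{n+1}/P_{n+1}$ by
$$
(gf)(m,j)=1_{j\geq0}\,2^{-j}f(m)\;,\qquad (vx)(m,j)=1_{j\geq0}\,2^jx(m)\quad\text{for }x:\Z^n\to\R/\Z\;.
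$$
Both maps are $P_n$-linear and $\Z^n$-equivariant. They satisfy $\tau g=2\cdot1_{j\geq1}\,g$ and $2\,\tau v=1_{j\geq1}\,v$. So $h=g\otimes v\otimes\pr^*$ satisfies $\tau h=1_{j\geq1}h$, and
$$
(1-\tau)h=1_{j=0}\,h=\kappa\otimes\pr^*\otimes\pr^*\;.
$$
Here we used that indicator functions lie in $P_{n+1}$ and can be moved across the tensor signs. Lemma \ref{Lem swindle} applies.

\medskip
\noindent (ii) \emph{From $L$ to the completed tensor product.} Let $Q$ be the cokernel of the injection $s(F)\otimes_Lb(A)\to s(F')$. We must show that $Q\otimes_PN$ is null.

Choose a locally finite cover of $U$ by charts $U_1,U_2,\dots$, each identified with an open subset of a torus, and functions $\phi_i\in C^\infty_c(U_i)$ with $\sum\phi_i^2=1$. For $y\in F'$, expand $\phi_iy$ in the real Fourier basis $e_\xi$ of the torus. This gives
$$
y=\sum_{i,\xi}y_{i,\xi}\otimes\phi_ie_\xi\;,\qquad y_{i,\xi}\in F\;.
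$$
Order the terms by increasing $i+|\xi|$, and let $T_jy$ be the sum of all but the first $j$ of them. Then $T_0=1$, each $(T_j-T_{j-1})y$ is a pure tensor, and $T_j$ preserves pure tensors. Only finitely many $i$ contribute on a compact set, Fourier coefficients decay rapidly, and the number of terms with $i+|\xi|\leq R$ grows polynomially in $R$. Hence for each continuous seminorm $q$ on $F'$ and each $a$ there is a continuous seminorm $q'$ with $q(T_jy)\leq(1+j)^{-a}q'(y)$ for all $j$ and $y$. We obtain a $P_n$-linear equivariant map
$$
h:s_n(F')\to s_{n+1}(F')\;,\qquad (hy)(m,j)=1_{j\geq0}\,T_jy(m)\;.
$$
It preserves families of pure tensors, so it descends to $Q$ by Lemma \ref{Lem pure}. The family $(1-\tau)hy-\kappa y$ has the value $(T_j-T_{j-1})y(m)$ for $j\geq1$ and vanishes otherwise. It is thus zero in $Q_{n+1}$, again by Lemma \ref{Lem pure}. Lemma \ref{Lem swindle}, applied to $h\otimes\pr^*$, completes the proof.
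\end{proof}

\begin{corollary}\label{Cor HH}
For $A=C^\infty(U)$, applying $\varepsilon$ at each point of $\Z^n$ gives a $\Phi$-equivalence
$$
CH\big(b(A);s(A)\big)\longrightarrow s(\cD(U))\;.
$$
\end{corollary}

\begin{proof}
The ring $P_n$ is a filtered union of separable $\Q$-algebras. So the map from $CH(b_n(A);s_n(A))$ to the Hochschild complex formed over $P_n$ is a quasi-isomorphism \cite[Theorem 1.2.13]{Lo}. In degree $k$ the latter is $s(A)\otimes_Pb(A)^{\otimes_Pk}$. By $k$ applications of Proposition \ref{Prop tensor}, its map to $s(C^\infty(U^{k+1}))$ is a $\Phi$-equivalence. Finally, $s(C^\infty(U^{\bullet+1}))\to s(\cD(U))$ is a $\Phi$-equivalence by \eqref{eq sum} and \eqref{eq HKR}.
\end{proof}

The operators $T_j$ are not natural in $U$. They serve only to prove that a natural map is a quasi-isomorphism, and this can be checked one manifold at a time.

\subsection{General operations on differential forms}
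\label{Sec Gen}

We now realize the infinite sums of the previous subsection within the site of manifolds. Let $\cC$ be the cone of $\varepsilon:CH(\cO;\cO)\to\cD$.

\begin{proposition}\label{Prop vanish}
For all $q$ and $V$, we have $R\iHom(\cC,\Omega^q_V)\simeq0$.
\end{proposition}

\begin{proof}
Fix a manifold $Y$ and put $\cG^q=\Omega^q_V(Y\times-)$. In steps (i)--(iii) we work in the derived category of presheaves of $\cO$-modules, and show that every morphism $\cC\to\cG^q[i]$ there is zero.

\medskip
\noindent (i) \emph{Summation in the target.} Let $S=\R\cup\{\infty\}$ be the real projective line, with $\Z$ acting by translation. For a manifold $U$, put
$$
R_n=C^\infty(U\times S^n)\;,\qquad \rho=\prod_{i=1}^n(1+t_i^2)^{-1}\in R_n\;.
$$
The ideal $\rho R_n$ is free of rank one and is invariant under $\Z^n$. Fix $\chi\in C^\infty(\R)$ with support in $[-\frac18,\frac18]$ and $\chi(0)=1$. For a complex $\cF$ of presheaves of $\cO$-modules, define a tower of such complexes by
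$$
(\Theta_n\cF)(U)=\rho R_n\otimes_{R_n}\cF(U\times S^n)\;.
$$
The transition map is pullback followed by multiplication of the first factor by $\chi(t_{n+1})$. The functor $\Phi\Theta$ preserves quasi-isomorphisms and commutes with shifts. Since $\Theta_0\cF=\cF$, there is a natural transformation $\eta:\cF\to\Phi\Theta\cF$.

We have $(\Theta_n\cG^q)(U)=\rho\,\Omega^q_V(Y\times U\times S^n)$. For $\alpha$ in this space the series $\sum_{m\in\Z^n}\alpha|_{Y\times U\times\{m\}}$ converges, because $S^n$ is compact and $\sum_m\rho(m)<\infty$. The sum is $\cO(U)$-linear, natural in $U$, invariant under $\Z^n$, and compatible with the transition maps. It defines a left inverse of $\eta_{\cG^q}$.

For any $c:\cC\to\cG^q[i]$ we have $\eta\circ c=\Phi\Theta(c)\circ\eta_\cC$. It therefore suffices to prove that $\eta_\cC=0$.

\medskip
\noindent (ii) \emph{Sequences as functions.} Let $B_n$ be the ring of smooth functions on $U\times(\Z^n+(-\frac13,\frac13)^n)$ whose derivatives of all orders are bounded in $t$, locally uniformly in $U$. Let $J_n$ be the space of smooth functions on $U\times\R^n$ that are supported in $U\times(\Z^n+[-\frac18,\frac18]^n)$ and whose derivatives of all orders decrease rapidly in $t$, locally uniformly in $U$. Then $J_n$ is a $B_n$-module. It is also an ideal of $R_n$ contained in $\rho R_n$. These form towers: for $B_n$ and $R_n$ we use pullback, and for $J_n$ we use pullback followed by multiplication by $\chi(t_{n+1})$.

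The vector fields $\partial/\partial t_i$ are smooth on $S^n$, so restriction is a ring map $R_n\to B_n$. With $A=C^\infty(U)$, there is also a ring map $b_n(A)\to B_n$, which sends $a$ to the function equal to $a(m)$ on the cube around $m$. The formula
$$
a\longmapsto\sum_m\chi(t_1-m_1)\cdots\chi(t_n-m_n)\,a(m)
$$
defines a $b_n(A)$-linear map $s_n(A)\to J_n$, and also a map $s_n(\cD(U))\to(\Theta_n\cD)(U)$. Letting $U$ vary, we obtain a diagram of towers of complexes of presheaves of $\cO$-modules
$$
\xymatrix@C=1.6em{
CH(b(\cO);s(\cO))\ar[r]\ar[d] & CH(B;J)\ar[d] & CH(R;J)\ar[l]_-{\gamma}\ar[r]\ar[d] & \Theta\, CH(\cO;\cO)\ar[d]\\
s(\cD)\ar[r] & \Theta\cD\ar@{=}[r] & \Theta\cD\ar@{=}[r] & \Theta\cD\;.
}
$$
Here $\cO$ acts on the coefficient modules, and $\Theta_nCH(\cO;\cO)=CH(R_n;\rho R_n)$. All vertical maps are given by the formula for $\varepsilon$. The second is well defined because a rapidly decreasing form on $U\times\R^n$ lies in $\rho\,\Omega^*(U\times S^n)$. The left square commutes because the functions in the image of $b_n(A)\to B_n$ are locally constant in $t$.

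At level $n=0$ every column is $\varepsilon$ and every horizontal map is the identity. By Corollary \ref{Cor HH}, the functor $\Phi$ takes the cone of the first column to a complex with no homology. If $\gamma$ is a quasi-isomorphism at each level, then $\eta_\cC$ factors through this complex in the derived category, and so is zero.

\medskip
\noindent (iii) \emph{The map $\gamma$ is a quasi-isomorphism.} Fix $n$ and $U$. For an everywhere positive $\sigma\in s_n(\R)$, viewed as an element of $B_n$, put $J^\sigma=\bigcap_k\sigma^kJ_n$. This is a $B_n$-submodule on which $\sigma$ acts bijectively, and $J^\sigma\subset J^{\sigma'}$ for $\sigma\leq\sigma'$.

The $J^\sigma$ exhaust $J_n$. Indeed, for $f\in J_n$, let $\epsilon_a(m)$ be the $a$th seminorm of $f$ on the cube around $m$. The countably many sequences $\epsilon_a^{1/k}$ are rapidly decreasing. A sum of small positive multiples of them and of $e^{-|m|}$ converges in the Fr\'echet space $s_n(\R)$ to some $\sigma$. Then $\epsilon_a=O(\sigma^k)$ for all $a$ and $k$, so $f\in J^\sigma$. We may thus replace $J_n$ by $J^\sigma$.

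Choose $\beta\in C^\infty_c((-\frac13,\frac13)^n)$ equal to $1$ on $[-\frac18,\frac18]^n$, and put $\psi=\sum_m\sigma(m)\beta(t-m)\in R_n$. This element annihilates the kernel and the cokernel of $R_n\to B_n$, so $R_n[\psi^{-1}]\cong B_n[\psi^{-1}]$. It acts on $J^\sigma$ as $\sigma$ does, hence bijectively. For a commutative $\Q$-algebra $\Lambda$ and a $\Lambda[\psi^{-1}]$-module $J'$, flat base change in $\mathrm{Tor}^{\Lambda\otimes\Lambda}(\Lambda,J')$ shows that $CH(\Lambda;J')\to CH(\Lambda[\psi^{-1}];J')$ is a quasi-isomorphism. Applying this to $R_n$ and $B_n$ proves the claim. We conclude that $R\Hom_\cO(\cC,\cG^q)\simeq0$ for all $q$.

\medskip
\noindent (iv) \emph{Removing $\cO$-linearity.} By adjunction,
$$
R\Hom_\Q(\cC,\cG^q)\simeq R\Hom_\cO\big(\cC,R\iHom_\Q(\cO,\cG^q)\big)\;.
$$
By Corollary \ref{Cor functions}, the inner term is $\cG^q\oplus\cG^{q-1}$, with the module structure $f\cdot(\alpha,\beta)=(f\alpha+df\wedge\beta,f\beta)$. This is an extension of $\cG^{q-1}$ by $\cG^q$, so the right hand side vanishes.
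\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{Thm main}]
(a) Fix $Y$ and let $\cG^q$ be as above. The complex $CH(\cO;\cO)$ is quasi-isomorphic to its normalization, which has $\cO\otimes\overline\cO^{\otimes k}$ in degree $k$. By Corollary \ref{Cor functions}, the groups $\Ext^*(CH(\cO;\cO),\cG^q)$ are computed by the complex of cochains \eqref{eq multi}. These all factor through $\varepsilon$, so the differential of this complex is zero. Hence the composite
$$
\Omega_V^{q-k}(Y)\oplus\Omega_V^{q-k-1}(Y)\longrightarrow\Hom(\Omega^k,\cG^q)\subset\bigoplus_{p\leq k}\Ext^{k-p}(\Omega^p,\cG^q)\overset{\varepsilon^*}{\longrightarrow}\Ext^k(CH(\cO;\cO),\cG^q)
$$
is bijective. The map $\varepsilon^*$ is bijective by Proposition \ref{Prop vanish}. So the first arrow is bijective and the summands with $p<k$ vanish. As $k$ is arbitrary, this proves (a).

\medskip
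(b) Put $M=\Omega^p$. It suffices to treat a manifold $X$, since in each form degree both sides come from complexes that take colimits of stacks to limits. Let $c\in H^i(M\times X;\Omega^q)$. Pull $c$ back along
$$
M^k\times M\to M\;,\qquad(\eta_1,\dots,\eta_k,\omega)\mapsto\omega+\textstyle\sum_a\eta_a\;,
$$
and apply $\pi_1$ in each variable $\eta_a$. Call the result $c^{(k)}$. By Lemma \ref{Lem linear} and (a), a class killed by $[2]-2$ in a variable $\eta$ is uniquely of the form $\eta\wedge c'+d\eta\wedge c''$, with $c'$ and $c''$ classes on the remaining factors. By uniqueness, $c'$ and $c''$ inherit the same property in the other variables. So $c^{(k)}$ is a sum of terms
\begin{equation}\label{eq terms}
\zeta_1\wedge\cdots\wedge\zeta_k\wedge c'\;,\qquad\zeta_a\in\{\eta_a,d\eta_a\}\;,\quad c'\in H^i(M\times X;\Omega^*)\;.
\end{equation}
In particular $c^{(k)}=0$ when $kp>q$.

Let $e_k(t,\omega)=(\omega,\dots,\omega,t\omega)$. For a compactly supported distribution $u$ on $\R$ we have
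$$
e_k^*c^{(k)}/u=\mu^*c/(u\circ\partial^k)\;.
$$
Indeed, both sides are obtained by pulling $c$ back along $(s_1,\dots,s_k,t,\omega)\mapsto(t+\sum s_a)\omega$ and taking the slant product with $\pi_1^{\otimes k}\otimes u$. Taylor's formula reads $\delta_1=\sum_{k<r}\frac1{k!}\delta_0\circ\partial^k+u_r\circ\partial^r$, where $u_r$ is a measure on $[0,1]$. Choosing $rp>q$, we get
$$
c=\sum_{k<r}\frac1{k!}\,c^{(k)}(\omega,\dots,\omega,0)\;.
$$
By \eqref{eq terms}, this is a polynomial in $\omega$ and $d\omega$ with coefficients in $H^i(X;\Omega^*)$.

Finally, the monomials of $\R[\omega,d\omega]$ are linearly independent over $\Omega^*(X)$. To see this, take
$$
\omega=\sum_{j\leq N}\big(dy_{j1}\cdots dy_{jp}+x_{j0}\,dx_{j1}\cdots dx_{jp}\big)
$$
on the product of $X$ with a euclidean space, with $N$ large, and evaluate at $x=y=0$.
\end{proof}

\begin{remark}[Closed forms]\label{Rem closed}
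The theorem fails for closed forms. For $p\geq1$, apply (a) to the resolution $\underline\R\to\Omega^0\to\cdots\to\Omega^{p-1}$ of $\Omega^p_{\rm cl}$. This gives $\Ext^p(\Omega^p_{\rm cl},\Omega^0)\cong\Hom_\Q(\R,\R)/\R$.
\end{remark}

\section{The differential Steenrod algebra}
\label{Sec Steenrod}

We now apply the acyclicity theorem to differential cohomology, beginning with stable operations between generalized theories. We write $\map$ for mapping spectra and $[-,-]$ for internal mapping objects, and we regard chain complexes as Eilenberg--MacLane spectra.

\subsection{Relationship with filtered spectra}
\label{Sec Fil}

Let $\mathrm{Fil}$ be the $\infty$-category of sequences $V=(V_0\to V_1\to\cdots)$ in the derived category $D(\R)$, with the Day convolution product. It is presented by complexes of $\mathbb N$-graded modules over the polynomial ring $\R[z]$, where $z$ has weight one. We write $V_\infty=\operatorname{colim}V_a$.

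\begin{definition}
A \emph{filtered spectrum} $\EE=(E,V)$ consists of a spectrum $E$, an object $V$ of $\mathrm{Fil}$, and an equivalence $E\otimes\R\simeq V_\infty$. These form the $\infty$-category $\mathrm{FSp}=\mathrm{Sp}\times_{D(\R)}\mathrm{Fil}$.
\end{definition}

This $\infty$-category is stable and presentably symmetric monoidal. Colimits and tensor products are formed componentwise, and
\begin{equation}\label{eq map}
\map(\EE,\EE')\simeq\map(E,E')\times_{\map_\R(V_\infty,V'_\infty)}\map_{\rm Fil}(V,V')\;.
\end{equation}
For $V$ in $\mathrm{Fil}$, let $\Omega(V)$ be the total complex of
$$
\Omega^0_{V_0}\overset{d\otimes z}{\longrightarrow}\Omega^1_{V_1}\overset{d\otimes z}{\longrightarrow}\Omega^2_{V_2}\longrightarrow\cdots\;.
$$
It maps to the de Rham complex with coefficients in $V_\infty$, which is equivalent to the constant sheaf $\underline{V_\infty}$. We associate to $\EE$ the sheaf of spectra
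$$
\widehat\EE=\underline E\times_{\underline{V_\infty}}\Omega(V)\;.
$$
This functor preserves colimits, and the wedge product makes it lax symmetric monoidal.

\begin{example}\label{Ex filtered}
(i) The unit $\mathbf 1=(\mathbb S,\R[z])$ gives the constant sheaf $\underline{\mathbb S}$.

\noindent (ii) Let $\mathbf e_p$ have $E=0$, $V_p=\R$, and $V_a=0$ for $a\neq p$. It gives $\Omega^p[-p]$.

\noindent (iii) The pair $(H\Z,z^p\R[z])$ gives $\underline\Z\times_{\underline\R}\Omega^{\geq p}\simeq\Z(p)$.

\noindent (iv) Let $C$ be a real cochain complex with $E\otimes\R\simeq C$, and let $V_a=C^{\geq n-a}$. Then $\Omega(V)$ consists of the $C$-valued forms of total degree at least $n$. So $\widehat\EE$ is the Hopkins--Singer refinement of $E$ in degree $n$ \cite{HS}, in the form given in \cite{BNV}. This includes differential $K$-theory and differential cobordism.
\end{example}

\begin{theorem}[Characterization of stable operations]\label{Thm filtered}
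For all $k\geq0$ and all filtered spectra $\EE_1,\dots,\EE_k,\EE$, the map
$$
\map(\EE_1\otimes\cdots\otimes\EE_k,\EE)\longrightarrow\map(\widehat\EE_1\otimes\cdots\otimes\widehat\EE_k,\widehat\EE)
$$
is an equivalence. The functor $\EE\mapsto\widehat\EE$ identifies $\mathrm{FSp}$ with the full subcategory of sheaves of spectra generated under colimits and shifts by the constant sheaves and the sheaves $\Omega^p$.
\end{theorem}

\begin{proof}
We first check that $\mathbf 1$ and the $\mathbf e_p$ generate $\mathrm{FSp}$ under colimits and shifts. The maps $V_a\to V_\infty$ give a morphism $\EE\to E\otimes\mathbf 1$, whose fiber has the form $(0,W)$ with $W_\infty=0$. Such a $W$ is the colimit over $N$ of the sequences $a\mapsto\mathrm{fib}(W_a\to W_{\max(a,N)})$. Each of these has finitely many nonzero terms, so it is a finite extension of sums of shifts of the $\mathbf e_p$.

Next we claim that the comparison map
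\begin{equation}\label{eq compare}
\widehat{[\mathbf e_p,\EE]}\longrightarrow[\,\widehat{\mathbf e}_p,\widehat\EE\,]
\end{equation}
is an equivalence. Resolve the filtered part of $\mathbf e_p$ by the free $\R[z]$-complex $\mathrm{Kos}$ on generators $e$ of weight $p$ and $e'$ of weight $p+1$, with $\partial e'=ze$. For $a\geq0$ put
$$
V'_a=\Hom_{\R[z]}(\mathrm{Kos},V)_a=\mathrm{fib}(V_{a+p}\to V_{a+p+1})\;.
$$
Then $V'_\infty\simeq0$, and \eqref{eq map} gives $[\mathbf e_p,\EE]=(0,V')$. So the source of \eqref{eq compare} is $\Omega(V')$.

Scalar multiplication is a smooth homotopy through additive maps from the identity of $\Omega^p$ to zero. Hence $[\Omega^p,-]$ vanishes on constant sheaves, and the target of \eqref{eq compare} is $[\Omega^p[-p],\Omega(V)]$. The sheaf $\Omega(V)$ is the limit of its quotients by the forms of degree at least $r$. Each layer of this tower is a product of shifts of sheaves $\Omega^q_W$, with $W$ a vector space. By Theorem \ref{Thm main}(a), only finitely many $q$ contribute on a given manifold, and the target is computed by the underived complex $\iHom(\Omega^p[-p],\Omega(V))$.

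With the appropriate sign, $\omega\mapsto\omega\,e\pm d\omega\,e'$ is a quasi-isomorphism $\Omega^p[-p]\to\Omega(\mathrm{Kos})$. So \eqref{eq compare} sends $\alpha\otimes\varphi$, with $\alpha$ an $a$-form and $\varphi\in V'_a$, to the operation
$$
\omega\longmapsto\pm\,\alpha\wedge\omega\otimes\varphi(e)\pm\alpha\wedge d\omega\otimes\varphi(e')\;.
$$
By Theorem \ref{Thm main}(a) this is an isomorphism of complexes, which proves the claim.

Both sides of the map in the theorem take colimits in each $\EE_i$ to limits. We may therefore assume that each $\EE_i$ is $\mathbf 1$ or some $\mathbf e_p$. Adjunction and \eqref{eq compare} then reduce $k$ to $0$. In that case both sides are $E\times_{V_\infty}V_0$, which is the value of $\widehat\EE$ at a point. The case $k=1$ is full faithfulness. Since the functor preserves colimits, its image is generated by the images of $\mathbf 1$ and the $\mathbf e_p$.
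\end{proof}

\begin{remark}
Together with \eqref{eq map}, the theorem reduces stable operations between these theories, their compositions and their Toda brackets to stable homotopy theory and linear algebra. Any sheaf assembled from constant sheaves and forms by successive extensions comes from a unique filtered spectrum, whatever the extension classes. By the multilinear statement, $E_n$-ring structures on $\widehat\EE$ correspond to $E_n$-ring structures on $\EE$ for $1\leq n\leq\infty$.
\end{remark}

\subsection{Stable and unstable operations on Deligne cohomology}
\label{Sec Ops}

A stable operation of degree $k$ and weight $w$ is a homotopy class of maps of sheaves of spectra $\Z(p)\to\Z(p+w)[k]$, where $p$ and $p+w$ are nonnegative. Let $\cA^k_\Z=H^k(H\Z;\Z)$ be the integral Steenrod algebra. Let $I:\Z(p)\to\Z$ be the underlying class, and let $j:\R/\Z[-1]\to\Z(q)$ be the inclusion of flat classes.

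\begin{corollary}[The differential Steenrod algebra]\label{Cor Steenrod}
The group $\widehat\cA^{k,w}$ of stable operations of degree $k$ and weight $w$ does not depend on $p$. It is
$$
\widehat\cA^{k,w}\cong
\begin{cases}
\cA^k_\Z & \text{if } w\leq0\text{ or }k\geq2,\\
\R/\Z & \text{if } w>0\text{ and }k=1,\\
0 & \text{if } w>0\text{ and }k\leq0.
\end{cases}
$$
An operation of positive weight is $j\phi I$ for a unique $\phi\in H^{k-1}(H\Z;\R/\Z)$. Composition makes $\widehat\cA^{*,*}$ a unital bigraded ring. A product of total degree $k\neq1$ is determined by the product of the underlying integral operations. The product of $r\in\Z=\widehat\cA^{0,w}$ and $\lambda\in\R/\Z=\widehat\cA^{1,w'}$, in either order, is $r\lambda$ if $w+w'>0$ and zero otherwise.
\end{corollary}

\begin{proof}
Put $q=p+w$. The complex of filtered maps $z^p\R[z]\to z^q\R[z]$ is $\R$ if $w\leq0$ and zero if $w>0$. By Theorem \ref{Thm filtered} and \eqref{eq map}, the spectrum $\map(\Z(p),\Z(q))$ is $\map(H\Z,H\Z)$ in the first case, and the fiber of $\map(H\Z,H\Z)\to H\R$ in the second. Since $\cA^0_\Z=\Z$ and $\cA^1_\Z=0$, this gives the groups. It also shows that passing to the underlying integral operation is injective for $k\neq1$.

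The cofiber of $j$ is $\Omega^{\geq q}$. By Theorem \ref{Thm main}(a), $R\Hom(\Z(p),\Omega^a)\simeq0$ for $a>p$. So for $w>0$ every operation lifts uniquely through $j$. The lift has a constant target, so it factors uniquely through $I$. Finally, the operations of degree zero are the integer multiples of the projections $\Z(p)\to\Z(q)$, and these commute with $I$ and $j$. This gives the remaining products.
\end{proof}

\begin{example}
The refined square $\widehat{Sq}^{2m+1}=j\Gamma_2Sq^{2m}\rho_2I$ of \cite{GS}, where $\rho_2$ is reduction mod $2$ and $\Gamma_2:\Z/2\hookrightarrow\R/\Z$, has degree and weight $2m+1$. For $m=0$ it is the element $\frac12$ of the circle $\widehat\cA^{1,1}$.
\end{example}

We turn to unstable operations. The stack $K(p,n)$ is constant if $p=0$ or $n<p$, and $K(1,1)$ is the manifold $U(1)$. We treat all the other cases. For $1\leq p\leq n$, the map $\Z(p)\to\Omega^{\geq p}\to\Omega^p[-p]$ defines a class $\iota\in H^{n-p}(K(p,n);\Omega^p)$. For $p=n$ it is the curvature form.

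\begin{theorem}[Characterization of unstable operations]\label{Thm unstable}
Let $1\leq p\leq n$ and $n\geq2$.
\begin{enumerate}
\item[{\rm (a)}] For every stack $X$, we have $\cH(K(p,n)\times X)\cong\R[\iota]\otimes_\R\cH(X)$.
\item[{\rm (b)}] Let $K$ be a finite product of such stacks $K(p_a,n_a)$. Then $\Pi K\simeq\prod_aK(\Z,n_a)$. Give the $a$th fundamental class the weight $p_a$, and let $F^q\subset H^*(\Pi K;\R)$ be spanned by the monomials of weight at least $q$. For all $m$ and $q\geq0$ there is an exact sequence
$$
0\to\frac{H^{m-1}(\Pi K;\R)}{F^q+H^{m-1}(\Pi K;\Z)}\to H^m(K;\Z(q))\to\{x\in H^m(\Pi K;\Z):x_\R\in F^q\}\to0\;.
$$
\end{enumerate}
In particular, with $k\geq0$ arbitrary for even $n$ and $k\in\{0,1\}$ for odd $n$,
$$
H^m(K(p,n);\Z(q))\cong\mathrm{Tors}\,H^m(K(\Z,n);\Z)\oplus
\begin{cases}
\Z & \text{if } m=kn\text{ and }q\leq kp,\\
\R/\Z & \text{if } m=kn+1\text{ and }q>kp,\\
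0 & \text{otherwise.}
\end{cases}
$$
\end{theorem}

\begin{proof}
(a) As before, we may assume that $X$ is a manifold. Present $K(p,n)$ by the simplicial sheaf $K_\bullet$ that corresponds under Dold--Kan to
$$
U(1)\to\Omega^1\to\cdots\to\Omega^{p-1}\;,
$$
with $U(1)$ in homological degree $n-1$. It maps onto the simplicial torus $\mathbb T_\bullet$ corresponding to $U(1)[n-1]$, and $K_j$ is the product of $\mathbb T_j$ with finitely many sheaves of forms. Let $W^j$ be the graded vector space of additive maps $K_j\to\Omega^*$. By Theorem \ref{Thm main}, the sheaf $K_j\times X$ is acyclic and
$$
\Omega^*(K_j\times X)=C^\infty\big(\mathbb T_j;\Omega^*(X)\big)\otimes_\R\Sym(W^j)\;,
$$
where $\Sym$ is the graded symmetric algebra. This decomposition is cosimplicial, so by the Eilenberg--Zilber theorem we may treat the factors separately.

The normalized complex of $W^\bullet$ has a basis consisting of the invariant form $d\omega_0$ on $U(1)$ and the forms $\omega_a$, $d\omega_a$ on $\Omega^a$ for $1\leq a<p$. The differential sends $\omega_a$ to $d\omega_{a-1}$. So the cohomology is spanned by $d\omega_{p-1}=\pm\iota$. In characteristic zero it follows that $\Sym(W^\bullet)$ has cohomology $\R[\iota]$.

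The first factor computes the cohomology of $\mathbb T_\bullet$ with coefficients in the sheaves $C^\infty(-;\Omega^q(X))$. Each of these is a retract of a finite sum of copies of $\cO(X\times-)$. Since $n\geq2$, the homology sheaves of $\Q[\mathbb T_\bullet]$ are $\Q$ in degree zero and, in positive degrees, summands of positive tensor powers of the sheaf $U(1)\otimes\Q=\overline\cO$. By Corollary \ref{Cor functions}, $R\iHom(\overline\cO,\cO)\simeq0$. So the first factor has cohomology $\Omega^*(X)$, in cosimplicial degree zero.

\medskip
(b) Sheaves of forms have contractible homotopy type, so $\Pi K(p,n)\simeq|\mathbb T_\bullet|\simeq K(\Z,n)$. The real fundamental class lifts to $H^n(K(p,n);\Omega^{\geq p})$, with image $\iota$ in $H^{n-p}(K(p,n);\Omega^p)$. Thus a monomial of weight $r$ in $H^*(\Pi K;\R)$ lifts to $\Omega^{\geq r}$, and its leading term is the corresponding monomial in the classes $\iota_a$. By (a), these leading terms form a basis of $\cH(K)$. So the spectral sequence of the filtration by form degree degenerates, and
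$$
H^*(K;\Omega^{<q})\cong H^*(\Pi K;\R)/F^q\;.
$$
The fiber sequence $\Z(q)\to\Z\to\Omega^{<q}$ now gives the exact sequence. For the last formula, recall that $H^m(K(\Z,n);\Z)$ is finitely generated, of rank one for $m=kn$ with $k$ as stated and of rank zero otherwise. The sequence splits because its left hand term is divisible.
\end{proof}

For $p=n$ and $q=m$ no circle occurs. We recover the characterization theorem of \cite{GS}, with the operations listed there read as generators of the group.

\subsection{Applications}
\label{Sec App}

Let $G$ be a Lie group with Lie algebra $\fg$. We write $H^*_{\rm sm}(G;-)$ for group cohomology with smooth cochains. The next result has the theorem of Freed and Hopkins as its case $i=0$.

\begin{theorem}[Derived Chern--Weil theorem]\label{Thm CW}
For all $i,k\geq0$,
$$
H^i(\BB_\nabla G;\Omega^{2k})\cong H^i_{\rm sm}(G;\Sym^k\fg^*)\;,\qquad H^i(\BB_\nabla G;\Omega^{2k+1})=0\;.
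$$
If $G$ is compact, then $\BB_\nabla G$ is acyclic.
\end{theorem}

\begin{proof}
The stack is presented by the nerve of the action of $G$ on $\Omega^1\otimes_\R\fg$ by gauge transformations. A $j$-simplex consists of a connection form $A$ at the vertex $0$ and gauge transformations $g_1,\dots,g_j$ from that vertex to the others. Put $g_0=1$. By Theorem \ref{Thm main}(b), the sheaf of $j$-simplices is acyclic, and its algebra of forms is freely generated over $\Omega^*(G^j)$ by the components of $A$ and $dA$. Equivalently, it is freely generated over $C^\infty(G^j)$ by the components of the curvature $F$ of $A$ and of
$$
\theta_a=A+dg_a\,g_a^{-1}\;,\qquad 0\leq a\leq j\;.
$$
The form $\theta_a$ is the connection form at the vertex $a$, transported by $\mathrm{Ad}(g_a)$. So a monotone map $\phi:[j']\to[j]$ sends $\theta_a$ to $\mathrm{Ad}(g_{\phi(0)})^{-1}\theta_{\phi(a)}$ and $F$ to $\mathrm{Ad}(g_{\phi(0)})^{-1}F$. The cosimplicial algebra of forms is therefore the diagonal of the bicosimplicial algebra
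$$
C^\infty\big(G^j;\,(\Lambda\fg^*)^{\otimes(l+1)}\otimes\Sym\,\fg^*\big)\;,
$$
with tensor products over $\R$ and with the generators of $\Sym\,\fg^*$ in form degree two. In the direction of $j$ this is the complex of smooth group cochains. In the direction of $l$ it is the Amitsur complex of $\Lambda\fg^*$, which the augmentation $\Lambda\fg^*\to\R$ contracts equivariantly onto $\R$. The Eilenberg--Zilber theorem gives the formula. For compact $G$, averaging kills smooth cohomology in positive degrees.
\end{proof}

Acyclicity passes to the moduli stacks of higher gauge theory.

\begin{proposition}\label{Prop bundle}
Let $X$ be an acyclic stack and $X'\to X$ a principal $\BB^{n-1}U(1)_\nabla$-bundle, with $n\geq2$. Then $X'$ is acyclic, and $\Omega^*(X')\cong\R[x]\otimes_\R\Omega^*(X)$ for an $n$-form $x$. The complex $\Omega^*(X')$ computes $H^*(\Pi X';\R)$.
\end{proposition}

\begin{proof}
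The curvature homomorphism associates to $X'$ an $\Omega^n$-torsor over $X$. It is trivial because $H^1(X;\Omega^n)=0$. So there is an $n$-form $x$ on $X'$ which, in any local trivialization, is the sum of $\iota$ and a form on the base. For a stack $Z$ over $X$, multiplication by the nonzero monomials $x^k$ of $\R[x]$ defines a map
$$
\bigoplus_kR\Gamma(Z;\Omega^{q-kn})\longrightarrow R\Gamma(Z\times_XX';\Omega^q)\;.
$$
By Theorem \ref{Thm unstable}(a), it is an equivalence when the bundle is trivial over $Z$. Both sides take colimits to limits, and $X$ is a colimit of such $Z$. So it is an equivalence for $Z=X$. The last claim follows from acyclicity and the Poincar\'e lemma, as in \cite{Gr}.
\end{proof}

\begin{example}[The Green--Schwarz field]
The fiber of $K(4,4)\to K(3,4)$ is $\Omega^3$, so $\Omega^3\to K(4,4)$ is a principal $\BB^2U(1)_\nabla$-bundle. Pull it back along the refined class $\frac12\widehat p_1:\BB_\nabla\mathrm{Spin}(N)\to K(4,4)$ of \cite{FSS}. The result is the stack $X'$ of spin connections together with a $B$-field whose field strength satisfies $dH=\frac12p_1(F)$. By Theorem \ref{Thm CW} and Proposition \ref{Prop bundle}, it is acyclic, and its forms are freely generated by $H$ over the Chern--Weil forms. The proposition can be applied again to $X'$. It thus covers every finite hierarchy of circle gauge fields of higher degree built in this way over a compact gauge group.
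\end{example}

\end{document}
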